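\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\Zpb}{{\overline{\mathbb Z}_p}}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\rb}{{\overline\rho}}
\newcommand{\pb}{{\overline\psi}}
\newcommand{\cris}{{\rm cris}}
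\newcommand{\dR}{{\rm dR}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Fl}{{\rm Fl}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[The Bernstein center and the formal Emerton-Gee stack]{The Bernstein center and global functions on the formal Emerton-Gee stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field and let $\cX_n$ be the formal Emerton-Gee stack of \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $K$, where $p\nmid 2n$. We show that every global function on $\cX_n$, and on its reduction modulo any power of $p$, is a function of the determinant. The ring of these functions is therefore the Bernstein center of the category of smooth $p$-power torsion representations of $\GL_n(K)$. Along the way we prove that the failure of potentially crystalline deformation rings to be normal in codimension one grows at most logarithmically with the ramification, and that potentially crystalline points of a fixed weight compute the supremum norm on local Galois deformation rings.
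\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines the ring of global functions on the Galois side of the categorical $p$-adic Langlands program of Emerton, Gee, and Hellmann \cite{EGH}, in its integral (`Banach') form, and identifies it with the center of the category on the automorphic side. The heart of the matter is a statement in characteristic $p$, which we prove by estimates in integral $p$-adic Hodge theory.

\subsection{The Bernstein center and functions on stacks of \texorpdfstring{$L$}{L}-parameters}
Let $K/\Qp$ be an extension of degree $d$, and put $G=\GL_n(K)$. We first recall two settings in which the center is known to be a ring of functions. For a prime $\ell\neq p$, Helm and Moss \cite{HM} identify the center of the category of smooth $W(\overline{\mathbb F}_\ell)$-linear representations of $G$ with the ring of invariant functions on the space of $n$-dimensional $L$-parameters. Their theorem is integral, and it yields the local Langlands correspondence in families.

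For $\ell=p$ and coefficients of characteristic zero, Le, Strauch, and Wang \cite{LSW} compute the center of the category of solid locally analytic representations of $G$. They identify a completion of it with the ring of functions on the rigid analytic stack of $(\varphi,\Gamma)$-modules over the Robba ring, under a reducedness hypothesis which has since been removed by Mikami \cite{Mik}. For the formal stack of \cite{EG} they determine the connected components, that is, the idempotent functions.

\subsection{Smooth \texorpdfstring{$p$}{p}-power torsion representations and the formal Emerton-Gee stack}
Let $E/\Qp$ be a sufficiently large finite extension, with ring of integers $\cO$, uniformizer $\varpi$, and residue field $k$. The valuation $v$ on $\overline E$ satisfies $v(p)=1$. Let $\cX_n$ be the Emerton-Gee stack over $\Spf\cO$, and put
\[
\cZ=\varprojlim_{a,\,U}\ (\cO/\varpi^a)[K^\times/U],
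\]
where $U$ runs over the open subgroups of $\cO_K^\times$. The determinant and local class field theory give a morphism $\det:\cX_n\to\Spf\cZ$, cf.\ \cite[7.2.17]{EG}.

\vskip8pt
{\it Result on global functions.} It is expected in \cite[\S1.5]{EGH} that $\cX_n$ carries no interesting global functions. We prove this in a form which is stable under base change.

\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:center}]\label{A}
Assume $p\nmid 2n$. Pullback along $\det$ gives isomorphisms
\[
\cZ\xrightarrow{\ \sim\ }\Gamma(\cX_n,\cO_{\cX_n})\qquad\text{and}\qquad
\cZ/\varpi^a\xrightarrow{\ \sim\ }\Gamma(\cX_n,\cO_{\cX_n}/\varpi^a)\quad(a\ge1).
\]
The last ring is isomorphic to the Bernstein center of the category of smooth $(\cO/\varpi^a)$-linear representations of $G$.
\end{thm}

The center itself was computed by Ardakov and Schneider \cite{AS}; see also \cite{Dot}. What is new is the Galois side. The method of \cite{LSW} rests on the Zariski density of trianguline points in characteristic zero, and it does not reach functions modulo $\varpi$. Such a function need not lift a priori, and a Zariski dense set of points need not detect it: the points $p,p^2,\dots$ are Zariski dense in $\Spec\Zp[[X]]$, but $X$ vanishes modulo $p$ at all of them. We overcome this with the next two theorems.

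\vskip8pt
{\it Result on potentially crystalline deformation rings.} Fix $\rb:G_K\to\GL_n(k)$ and a Hodge type. Here $p$ is arbitrary.

\begin{thm}[Theorem \ref{thm:conductor}]\label{B}
There is a constant $C$ with the following property. Let $L/K$ be a finite Galois extension, and let $\Spec A$ be a reduced union of irreducible components of the framed deformation spaces of $\rb$ of the given Hodge type which become crystalline over $L$. If $g\in A$ satisfies
\[
v(g(x))\ \ge\ C\,(1+\log[L:K])
\]
at all points $x:A\to\Zpb$, then $g$ vanishes in the local rings of $A/p$ at its minimal primes.
\end{thm}

The logarithm cannot be removed, as the group rings $\cO[\mathbb Z/p^j]$ show for $n=1$. The proof bounds the order of the cup product of two crystalline cohomology classes (Theorem \ref{thm:cup}). For a fixed field $L$, torsion crystalline classes were studied by Iovita and Marmora \cite{IM}. Bounds which are logarithmic in the ramification index are known for morphisms of finite flat group schemes, by work of Bondarko and of Vasiu and Zink, cf.\ \cite{VZ}.

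\vskip8pt
{\it Result on density.} Let $R^\psi$ be the framed deformation ring of $\rb$ with the fixed determinant $\psi$ of \ref{para:det}.

\begin{thm}[Theorem \ref{thm:density}]\label{C}
Assume $n\geq 2$ and $p\nmid2n$, and let $F\in R^\psi\setminus\varpi R^\psi$. Then $\inf_x v(F(x))=0$, where $x$ runs over the potentially crystalline points with Hodge-Tate weights $\{0,\dots,n-1\}$ and supercuspidal type.
\end{thm}

The Zariski density of supercuspidal points is due to Emerton and Pa\v sk\=unas \cite{EP} together with B\"ockle, Iyengar, and Pa\v sk\=unas \cite{BIP}. Theorem \ref{C} is the integral refinement. It is a non-abelian counterpart of Monsky's results on the values of power series at $p$-power torsion points \cite{Mon}.

Let us indicate how Theorem \ref{A} follows. A global function $f$ modulo $\varpi$ with fixed determinant is constant on the points of a given supercuspidal type, because those points are parametrized by a flag variety. Suppose that $f$ vanishes at $\rb$ and that the type has conductor $p^{2r}$. By Theorem \ref{B}, a power $f^N$ with $N=O(r)$ then kills the reduction of the patched module of \cite{CEG} for this type. On the other hand, the reduction of the type detects the Iwasawa algebra up to an order which is exponential in $r$ (Proposition \ref{prop:radon}). Comparing the two rates shows that $f$ is nilpotent on the whole patched module modulo $\varpi$ and the center. A count of multiplicities, which also proves Theorem \ref{C}, then forces $f=0$.

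\vskip8pt
{\it Relation with the conjectural functor.} A fully faithful functor as in \cite[6.1.15]{EGH} would give a homomorphism from the functions on $\cX_n$ to the Bernstein center. For $\GL_2(\Qp)$ such a functor is constructed by Dotto, Emerton, and Gee \cite{DEG}, and we claim no novelty for Theorem \ref{A} in that case. Our proof does not assume that the functor exists. The hypothesis $p\nmid2n$ is the one under which patched modules are constructed in \cite{CEG}, and we do not treat the remaining primes.

\section{Crystalline classes over ramified fields}

\subsection{Period matrices}

\begin{para}{\it Conventions.}
Fix an integer $h\ge1$. Let $L/\Qp$ be a finite extension with ramification index $e$ and uniformizer $\pi$. Let $W$ be the Witt ring of its residue field and $P\in W[u]$ the minimal polynomial of $\pi$. We map $\fS=W[[u]]$ to $A_{\inf}$ by $u\mapsto[\pi^\flat]$. A {\it crystalline lattice} is a $G_L$-stable $\Zp$-lattice in a crystalline representation with Hodge-Tate weights in $[-h,h]$.

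We regard $t^{-r}B^+_\cris$ as a Banach space with unit ball $t^{-r}A_\cris$, and $B_r=B^+_\dR/t^r$ as a Banach algebra whose unit ball is the image of $A_{\inf}$. This also norms $t^{-r}B^+_\dR/B^+_\dR$. These spaces do not depend on $L$, and $G_L$ acts on them continuously by isometries. Their tensor products with a lattice carry the maximum norm of the coordinates.

In this section an element is called {\it moderate} if its norm is at most $(pe)^C$, with $C$ depending only on $p$ and $h$. In particular $C$ does not depend on $L$, on the lattice, or on its rank. Since the norms are ultrametric, sums of any length preserve such a bound. Fixed continuous linear and bilinear maps preserve moderateness too.
\end{para}

\begin{lemma}\label{lem:OL}
The elements of $\cO_L$ are moderate in $B_{3h}$.
\end{lemma}

\begin{proof}
Put $r=3h$. The different $P'(\pi)$ divides $pe$ in $\cO_L=\fS/P$, so $P'(u)$ divides $(pe)^r$ in $\fS/P^r$. Hence $z=P(u)/P'(u)^2\in B_r$ is moderate, and $z^r=0$. Write $\pi=u+P'(u)y$ with $y$ nilpotent. The equation $P(\pi)=0$ reads $z+y+y^2Q(y)=0$ with $Q\in\fS[y]$, so $y\in z\fS[z]$. Therefore $\cO_L=W[\pi]\subset\sum_{i<r}\fS z^i$.
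\end{proof}

\begin{prop}\label{prop:periods}
Let $T$ be a crystalline lattice with a fixed basis, and $V=T[1/p]$.
\begin{enumerate}[(i)]
\item There is a basis of $D_\cris(V)$ with matrix $\Pi$ such that the entries of $\Pi^{\pm1}$ are moderate elements of $t^{-h}B^+_\cris$.
\item There are a basis $(d_j)$ of $D_\dR(V)$ and integers $i_j$ such that $(t^{-i_j}d_j)$ is a basis of $V\otimes B^+_\dR$, whose matrix $\Pi'$ and its inverse have moderate entries in $B_h$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We make Dwork's trick quantitative. Let $\fM$ be the Breuil-Kisin module of $T$ and $\Phi$ its Frobenius matrix in some basis. We use the following facts from \cite[1.2.6, 2.1.5]{Kis06}; see also \cite[4.4, 4.28, 4.34]{BMS}. The matrices $P^h\Phi^{\pm1}$ have entries in $\fS$. With $\mu=[\epsilon]-1$, one has
\[
\mu^h\,T\otimes A_{\inf}\ \subset\ \varphi^*\fM\otimes_\fS A_{\inf}\ \subset\ \mu^{-h}\,T\otimes A_{\inf}.
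\]
Finally, $D_\cris(V)$ is the image of the Frobenius-equivariant section of $\varphi^*\fM\to\varphi^*\fM/u$ over $B^+_\cris$. With $\Phi_j=\varphi^j(\Phi)$, the matrix of this section is $Y=\lim Y_j$, where
\[
Y_j=\Phi_1\cdots\Phi_j\,\Phi_j(0)^{-1}\cdots\Phi_1(0)^{-1}.
\]
Since $\mu$ divides $t$ in $B_\cris^+$, it suffices to show that $Y^{\pm1}$ is moderate.

For $j\ge1$ the element $\varphi^j(P)/p$ is a unit of $A_\cris$. So $\Phi_j^{\pm1}$ and $\Phi_j(0)^{\pm1}$ have entries in $p^{-h}A_\cris$, and $\Phi_j^{\pm1}-\Phi_j(0)^{\pm1}$ has entries in $p^{-2h}u^{p^j}A_\cris$. Moreover $u^{pe}\in pA_\cris$. Hence $Y_j^{\pm1}-Y_{j-1}^{\pm1}$ has entries in
\[
p^{-(2j+1)h+\lfloor p^{j-1}/e\rfloor}A_\cris .
\]
The exponent tends to infinity with $j$, and it is bounded below by $-C(1+\log_pe)$.

(ii) The basis from (i) spans an $\cO_L$-lattice in $D_\dR(V)$. Choose a basis $(d_j)$ of this lattice adapted to the Hodge filtration, with $d_j$ of degree $i_j\in[-h,h]$. Then $\Pi'=\Pi\cdot Q\cdot{\rm diag}(t^{-i_j})$ with $Q$ invertible over $\cO_L$, and $\Pi'$ is invertible over $B^+_\dR$. By (i) and Lemma \ref{lem:OL}, the entries of $t^{2h}\Pi'^{\pm1}$ are moderate in $B_{3h}$. We conclude because $t^{2h}:B_h\to B_{3h}$ is a closed embedding of Banach spaces.
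\end{proof}

\subsection{Cup products}
As usual $H^1_f(G_L,T)$ is the preimage of $H^1_f(G_L,T[1/p])$.

\begin{lemma}\label{lem:trivialize}
Let $T$ be a crystalline lattice and $\xi$ a cocycle with class in $H^1_f(G_L,T)$. There are moderate elements $a\in T\otimes t^{-h}B^+_\cris$ and $a'\in T\otimes B_h$ with $\xi(g)=(g-1)a$ and $\xi(g)=(g-1)a'$ for all $g\in G_L$.
\end{lemma}

\begin{proof}
Let $0\to T\to\cE\xrightarrow{\lambda}\Zp\to0$ be the extension defined by $\xi$, and let $x_0\in\cE$ be the lift of $1$ with $\xi(g)=(g-1)x_0$. It suffices to find a moderate invariant lift of $1$ in each of the two spaces, and to subtract it from $x_0$. Apply Proposition \ref{prop:periods} to the crystalline lattice $\cE$, and view $\lambda$ as a row vector over $\Zp$. One of its entries is a unit.

The row vector $\lambda\Pi$ has entries $c_j\in W[1/p]$. From $\lambda=(\lambda\Pi)\Pi^{-1}$ we see that some $c_j$ is nonzero with moderate inverse. The $j$-th column of $\Pi$ divided by $c_j$ is the first lift.

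The row vector $\lambda\Pi'$ has entries $c'_jt^{-i_j}\in B^+_\dR$ with $c_j'\in L$. Their images in $\Cp$ are $c'_j$ if $i_j=0$, and zero otherwise. Reducing $\lambda=(\lambda\Pi')\Pi'^{-1}$ modulo $t$, we find $j$ with $i_j=0$ such that $c_j'^{-1}$ is moderate in $\Cp$. It is then moderate in $B_h$ by Lemma \ref{lem:OL}, and $c_j'^{-1}d_j$ is the second lift.
\end{proof}

\begin{thm}\label{thm:cup}
There is an integer $0\le c\le C(1+\log e)$, with $C$ depending only on $p$ and $h$, such that for all crystalline lattices $T_1,T_2$ the cup product
\[
H^1_f(G_L,T_1)\times H^1_f(G_L,T_2)\longrightarrow H^2(G_L,T_1\otimes_\Zp T_2)
\]
is killed by $p^c$.
\end{thm}

\begin{proof}
Put $X=t^{-2h}B^+_\cris$. By \cite[5.3.7]{Fon} there is an exact sequence of Banach spaces
\[
0\to\Qp\to X\xrightarrow{\ \beta\ }X\oplus t^{-2h}B^+_\dR/B^+_\dR\to0,\qquad \beta(x)=\big((1-\varphi)x,\ x\bmod B_\dR^+\big).
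\]
Let $\xi_1,\xi_2$ be cocycles representing the two classes. Let $a,a'$ be the elements which Lemma \ref{lem:trivialize} attaches to $\xi_1$, and let $b\in T_2\otimes t^{-h}B^+_\cris$ be moderate with $\xi_2(g)=(g-1)b$. Then $\beta(b)=(z,w)$ is moderate and invariant, and both $z$ and $w$ have a pole of order at most $h$. So $(a\otimes z,\,a'\otimes w)$ is well defined and moderate. By the open mapping theorem it equals $\beta(x)$ for a moderate $x\in T_1\otimes T_2\otimes X$.

Consider the continuous cochain $\kappa(g)=\xi_1(g)\otimes gb-(g-1)x$. Its values are moderate, and
\[
\beta(\kappa(g))=\xi_1(g)\otimes(z,w)-(g-1)(a\otimes z,\,a'\otimes w)=0 .
\]
Hence $\kappa$ takes values in $p^{-c}\,T_1\otimes T_2$ with $c$ as claimed. Its coboundary is $-\xi_1\cup\xi_2$.
\end{proof}

\section{On the singularities of potentially crystalline deformation rings}

\subsection{Differentials}

\begin{para}{\it Basic setup.}
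Let $R$ be the framed deformation ring over $\cO$ of $\rb:G_K\to\GL_n(k)$, and fix a Hodge type. Let $\cO'$ be the ring of integers of a finite extension of $E$. For an inertial type $\tau$ over $\cO'[1/p]$, let $R^\tau$ be the reduced $\cO'$-flat quotient of $R\otimes_\cO\cO'$ which classifies potentially crystalline lifts of this Hodge type and of inertial type $\tau$. By \cite[2.7.7, 3.3.8]{Kis08} the moduli description holds for points in all finite $\cO'[1/p]$-algebras, and $R^\tau[1/p]$ is regular and equidimensional, of a dimension $m$ which is independent of $\tau$.

Let $L/K$ be finite Galois. An {\it $L$-quotient} of $R$ is a reduced quotient $A$ of some $R\otimes\cO'$ whose spectrum is a union of irreducible components of schemes $\Spec R^\tau$ with $\tau|_{I_L}$ trivial. Several types $\tau$ may occur. The scheme $\Spec A[1/p]$ is open and closed in $\coprod_\tau\Spec R^\tau[1/p]$. A {\it point} of $A$ is a continuous $\cO'$-algebra map $x:A\to\Zpb$.

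In this section $C$ denotes constants which depend only on $K$, $\rb$ and the Hodge type. They do not depend on $L$, $\cO'$ or $A$.
\end{para}

\begin{prop}\label{prop:omega}
Let $A$ be an $L$-quotient and $\Omega$ its module of continuous differentials over $\cO'$. Let $x:A\to\cO''$ be a point with values in the ring of integers of a finite extension $E''$. Then the torsion submodule of $\Omega\otimes_{A,x}\cO''$ is killed by $p^c$ with $c\le C(1+\log[L:K])$.
\end{prop}

\begin{proof}
By duality we must show that for every continuous $\cO'$-derivation $\delta:A\to E''/\cO''$, the derivation $p^c\delta$ lifts to $E''$. Let $\rho$ be the universal representation, and let $T=M_n(\cO'')$ with the adjoint action through $\rho_x$. Put $V=T[1/p]$. Then $\delta$ corresponds to the cocycle $\xi(g)=\delta(\rho(g))\rho_x(g)^{-1}$ with values in $V/T$.

The derivation $\delta$ kills an open ideal. The kernels of the points of $A$ have intersection zero, and $A$ is compact. Hence $x$ and $\delta$ factor through a reduced quotient $B$ of $A$ which is finite and flat over $\Zp$. Let $G_L$ act on $M_n(B\otimes_\Zp B)$ by $g\cdot X=(\rho(g)\otimes1)X(1\otimes\rho(g))^{-1}$. This is a lattice in a crystalline representation, with weights bounded in terms of the Hodge type. Let $I_B$ be the kernel of $B\otimes_\Zp B\to B$ and put $T_1=M_n(I_B)$. The cocycle $\Xi(g)=g\cdot1-1$ has class in $H^1_f(G_L,T_1)$. The map
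\[
I_B\to E''/\cO'',\qquad \textstyle\sum b_i\otimes b_i'\mapsto\sum\delta(b_i)\,x(b'_i),
\]
is $B\otimes B$-linear. It induces an equivariant map $T_1\to V/T$ which sends $\Xi$ to $\xi|_{G_L}$.

Apply Theorem \ref{thm:cup} to $T_1$ and $T_2=\Hom_\Zp(T,\Zp(1))$. It shows that $p^{c}\xi|_{G_L}$ is orthogonal to $H^1_f(G_L,T_2)$ under Tate duality. By \cite[3.8]{BK} it lies in the image of $H^1_f(G_L,V)$. By corestriction, the class of $p^{c}[L:K]\xi$ lies in the image of $H^1_f(G_K,V)$. Coboundaries lift, so the cocycle $p^{c}[L:K]\xi$ lifts to a cocycle $\tilde\xi$ with class in $H^1_f(G_K,V)$.

The deformation $(1+\varepsilon\tilde\xi)\rho_x$ over $E''[\varepsilon]/(\varepsilon^2)$ is potentially crystalline of the same types as $\rho_x$. It is therefore classified by a map from $A$, which is the required lift of $p^{c}[L:K]\delta$. It remains to note that $v([L:K])\le\log_p[L:K]$.
\end{proof}

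\subsection{The conductor}
Let $\widetilde A$ be the normalization of an $L$-quotient $A$, and let $J=\Fitt_m(\Omega)$ be the Jacobian ideal. We include the short proof of the following case of the theorem of Lipman and Sathaye \cite{LS}.

\begin{lemma}\label{lem:jacobian}
One has $J\widetilde A\subset A$.
\end{lemma}

\begin{proof}
By prime avoidance, we can modify topological generators $x_1,\dots,x_s$ of $A$ over $\cO'$ by elements of $\fm_A^2$ so that any $m$ of them form a system of parameters of $A/p$. For such a subset let $S$ be the power series ring over $\cO'$ in these $m$ elements. Then $A$ is finite, torsion-free and generically \'etale over $S$. Comparing Jacobian minors, $J$ is the sum over all subsets of the ideals $\Fitt_0(\Omega_{A/S})$.

Let $I$ be the kernel of $A\otimes_SA\to A$. An element $a\in\Fitt_0(\Omega_{A/S})$ is the image of some $\sum a_i\otimes b_i\in\Fitt_0(I)\subset{\rm Ann}(I)$. Over the fraction field of $S$ this tensor is $a\otimes 1$ times the diagonal idempotent. So $ay=\sum a_i{\rm Tr}(b_iy)$ for $y\in\widetilde A$. The traces lie in $S$, because $S$ is normal.
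\end{proof}

\begin{thm}\label{thm:conductor}
There is a constant $C$ such that the following holds for all $L$ and all $L$-quotients $A$. If $g\in A$ satisfies $v(g(x))\ge C(1+\log[L:K])$ at all points $x$, then $ag\in pA$ for some $a\in A$ which lies in no prime minimal over $pA$.
\end{thm}

\begin{proof}
We use the fact that an element of $A[1/p]=\widetilde A[1/p]$ with integral values at all points lies in $\widetilde A$ \cite[7.3.6]{dJ}. The number of generators of $\Omega$ is bounded in terms of $R$. So Proposition \ref{prop:omega} gives an integer $c\le C(1+\log[L:K])$ such that, at each point, one of the generators $a_1,\dots,a_l$ of $J$ has valuation at most $c$.

We claim that $p^c\in J\widetilde A_\fq$ for each height one prime $\fq\ni p$ of $\widetilde A$. If not, then every $a_i$ has larger valuation than $p^c$ in the discrete valuation ring $\widetilde A_\fq$. So there are $N\ge1$ and $y\in\widetilde A\setminus\fq$ with $ya_i^N\in p^{cN+1}\widetilde A$ for all $i$. Then $v(y(x))\ge1$ at all points, so $y\in p\widetilde A\subset\fq$. This is a contradiction.

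Let $\Sigma\subset A$ be the complement of the union of the primes minimal over $pA$. By the claim, $p^c\in J\,\Sigma^{-1}\widetilde A$. If $v(g(x))\ge c+1$ at all points, then Lemma \ref{lem:jacobian} gives
\[
g\in p^{c+1}\widetilde A\subset pJ\,\Sigma^{-1}\widetilde A\subset p\,\Sigma^{-1}A .\qedhere
\]
\end{proof}

\section{Supercuspidal points}

From now on $n\ge2$ and $p\nmid2n$. The Hodge-Tate weights are $\{0,\dots,n-1\}$ at every embedding, with the sign conventions of \cite{CEG}. We fix $\rb$ and enlarge $E$ once, so that the patched module below is defined over $\cO$, $E$ contains the roots of unity of the field $K'$ below, and $E(\mu_{p^\infty})/E$ is totally ramified. The symbols $O(\cdot)$, $\ll$, $\gg$ refer to constants independent of the integer $r$.

\subsection{Types and patched modules}

\begin{para}\label{para:types}{\it A family of supercuspidal types.}
Put $G_0=\GL_n(\cO_K)$, $G_1=1+\fm_KM_n(\cO_K)$, $Z_1=1+\fm_K$, and $G(r)=1+p^rM_n(\cO_K)$ for $r\geq1$. Let $K'/K$ be unramified of degree $n$, with Frobenius ${\rm Fr}$. Identify $M_n(\cO_K)$ with $\End_{\cO_K}(\cO_{K'})=\bigoplus_{i=0}^{n-1}\cO_{K'}{\rm Fr}^i$, and let ${\rm pr}$ be the projection to the summand $\cO_{K'}$. Put
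\[
H=\cO_{K'}^\times,\qquad H_1=1+\fm_{K'},\qquad J_r=H_1G(r).
\]

Let $\Theta_r$ be the set of characters $\chi$ of $H/Z_1(1+p^{2r}\cO_{K'})$ whose restriction to $1+p^{2r}\fm_{K'}^{-1}$ has $n$ distinct Galois conjugates. Such restrictions correspond to trace zero generators of the residue field extension, and these exist as $p\nmid n$. Hence
\[
|\Theta_r|\gg p^{2rd(n-1)},\qquad [G_1:J_r]\gg p^{rd(n^2-n)}.
\]
A character $\chi\in\Theta_r$ extends to $HG(r)$ by $1+x\mapsto\chi(1+{\rm pr}(x))$ for $1+x\in G(r)$. Let
\[
\sigma_\chi=\Ind_{HG(r)}^{G_0}\chi,
\]
a lattice over the ring of integers $\cO_r$ of $E(\mu_{p^{2r}})$. The residue field of $\cO_r$ is $k$. The representation $\sigma_\chi[1/p]$ is the type of a supercuspidal inertial class. Its inertial type $\tau_\chi$ is the sum of the $n$ conjugates of $\chi$, viewed as characters of $I_K=I_{K'}$; see \cite{Hen,BH}. (Another normalization would replace $\chi$ by $\chi^{-1}$, which makes no difference below.) All $\tau_\chi$ are trivial on the inertia group of a Galois extension $L_r/K$ with $\log[L_r:K]=O(r)$, namely a class field of $K'$ of conductor $p^{2r}$.

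The set $\Theta_r$ is stable under twisting by characters of $H/H_1$. The sum of the $\sigma_\chi$ over one orbit is induced from a character of the pro-$p$ group $J_r$, and its reduction to $k$ is $\Ind_{J_r}^{G_0}k$. In particular every irreducible $k$-representation of $G_0$ occurs in the reduction of some $\sigma_\chi$.
\end{para}

\begin{para}\label{para:det}{\it Determinants.}
Let $\psi$ be the lift of $\pb=\det\rb$ which is the product of a Teichm\"uller character and the power of the cyclotomic character of Hodge-Tate weight $n(n-1)/2$. Let $R^\psi$ be the quotient of $R$ with determinant $\psi$. By \cite[\S5]{BIP} it is $\cO$-flat, and $R^\psi/\varpi$ is a domain of dimension $(n^2-1)(d+1)$.

Since $p\nmid n$, every lift of $\rb$ is uniquely the twist of a lift with determinant $\psi$ by a residually trivial character. Thus $R=R^\psi\widehat\otimes_\cO R_{\pb}$, where $R_{\pb}$ is the deformation ring of $\pb$. In this way we also regard $R^\psi$ as a subring of $R$. Since $\det\tau_\chi$ is tame, the twisting character of a lift of type $\tau_\chi$ is unramified. So $R\to R^{\tau_\chi}$ factors through the quotient $R^\psi[[y]]$ of unramified twists. Moreover
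\[
b:=\dim R^\psi[[y]]-\dim R^{\tau_\chi}=d\left(\tfrac{n(n+1)}2-1\right)
\]
whenever $R^{\tau_\chi}\neq0$.
\end{para}

\begin{para}{\it Input from patching.}
By \cite[6.4.4]{EG}, $\rb$ has a potentially diagonalizable lift of regular weight. So \cite[\S2, 4.17, 4.18]{CEG} provides a power series ring $S$ over $\cO$, a complete noetherian local $S$-algebra $R_\infty=R\widehat\otimes_\cO R'$ with $R'$ flat over $\cO$ and equidimensional, and an $R_\infty[[G_0]]$-module $M\ne0$. Write $M(\sigma)=(M\otimes_\cO\sigma)_{G_0}$. The following properties hold, also after any finite extension of coefficients.
\begin{enumerate}[(a)]
\item $M$ is finitely generated and projective over $S[[G_0]]$. In particular $M(-)$ is exact.
\item $R_\infty$ acts on $M(\sigma_\chi)$ through a reduced quotient whose spectrum is a union of irreducible components of $\Spec(R_\infty\otimes_RR^{\tau_\chi})$, of dimension $\dim S$.
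\item $M(\sigma_\chi)[1/p]$ is locally free of rank one on its support.
\end{enumerate}

Let $\Theta\subset\Theta_r$, and let $\cO'\supset\cO_r$ be a finite extension with uniformizer $\varpi'$. Put $M_\Theta=\bigoplus_{\chi\in\Theta}M(\sigma_\chi\otimes_{\cO_r}\cO')$. Let $A_\Theta$ and $\bbT_\Theta$ be the images of $R\otimes\cO'$ and $R_\infty\otimes\cO'$ in $\End(M_\Theta)$. An irreducible component of a product of two rigid spaces surjects onto a component of each factor, and the components of our rings correspond to those of their rigid generic fibers \cite{Con}. Hence $A_\Theta$ is an $L_r$-quotient of $R$, and each of its points lifts to $\bbT_\Theta$.
\end{para}

\begin{lemma}\label{lem:transfer}
There is a constant $C$, independent of $r$, $\Theta$ and $\cO'$, such that the following hold for $g\in R\otimes\cO'$.
\begin{enumerate}[(i)]
\item If $g$ kills $M_\Theta/\varpi$, then $v(g(x))\ge v(\varpi)$ at all points of $A_\Theta$.
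\item If $v(g(x))\ge Cr$ at all points of $A_\Theta$, then $g$ vanishes in the local rings of $\bbT_\Theta/\varpi'$ at its minimal primes, and $g$ kills $M_\Theta/\varpi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The element $g/\varpi$ preserves the finite faithful $\bbT_\Theta$-module $M_\Theta$. So it is integral over $\bbT_\Theta$.

(ii) A minimal prime of $\bbT_\Theta/\varpi'$ has dimension $\dim S-1$, so it is a minimal prime of $R_\infty\otimes_RA_\Theta/\varpi'$. As $R_\infty$ is flat over $R$, it lies over a minimal prime of $A_\Theta/\varpi'$. The first assertion now follows from Theorem \ref{thm:conductor}. By (a) the module $M_\Theta/\varpi'$ is finite free over $S/\varpi$. It therefore has no embedded primes, which gives the second assertion.
\end{proof}

\subsection{Density for the supremum norm}
We write $A_r$ and $\bbT_r$ for the rings attached to $\Theta=\Theta_r$ and $\cO'=\cO_r$, and $\varpi_r$ for a uniformizer of $\cO_r$.

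\begin{thm}\label{thm:density}
Let $F\in R^\psi\setminus\varpi R^\psi$ and $\epsilon>0$. For all large $r$ there is a point $x$ of $A_r$ with $v(F(x))<\epsilon$.
\end{thm}

\begin{proof}
We estimate the rank $\varrho_r$ of $\bbT_r$ over $S\otimes\cO_r$ in two ways.

{\it Step 1. Lower bound.} Different inertial types have disjoint supports in characteristic zero, and each $\tau_\chi$ comes from $n$ characters. By (c), $n\varrho_r$ is the sum of the ranks of the $M(\sigma_\chi)$. Each twisting orbit in $\Theta_r$ contributes the rank of the free $S[[J_r]]$-module $M$, which is at least $[G_1:J_r]$. By \ref{para:types},
\[
\varrho_r\gg p^{2rd(n-1)}\,p^{rd(n^2-n)}=p^{2rb}.
\]

{\it Step 2. The special fiber.} Put $\overline R_\infty=(R^\psi[[y]]\widehat\otimes R')/\varpi$. This ring has dimension $\dim(S/\varpi)+b$ and surjects onto $\bbT_r/\varpi_r$. It is flat over the domain $R^\psi/\varpi$, so $F$ is a nonzerodivisor in it.

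Let $M_0=\bigoplus_\sigma M(\sigma)$, where $\sigma$ runs over the irreducible $k$-representations of $G_0$. By exactness and \ref{para:types}, the support of $M_0$ is $\Spec(\bbT_r/\varpi_r)$ for every $r$. Let $\fP$ run over its finitely many generic points. They are the points above the generic point of $S/\varpi$, with finite residue field extensions. Hence
\[
\varrho_r\ll\sum_\fP{\rm length}\,(\bbT_r/\varpi_r)_\fP .
\]
Let $I\subset R$ be the annihilator of $M_0$. Then $R/I$ is a quotient of $A_1/\varpi_1$, so $\dim R_\infty/IR_\infty\le\dim S/\varpi$. Thus $I$ generates an ideal of definition in the local ring $\overline R_{\infty,\fP}$, which has dimension at most $b$.

{\it Step 3. Upper bound.} The group $G(1)$ is uniform, so the algebra $k[G_0/G(2r)]$ has Loewy length $l=O(p^{2r})$. It acts on $\sigma_\chi/\varpi$, and therefore $I^l$ kills $M(\sigma_\chi)/\varpi$. Apply both parts of Lemma \ref{lem:transfer} to powers of a fixed finite set of generators of $I$. We find $j=O(rp^{2r})$ such that $I^j$ vanishes in each $(\bbT_r/\varpi_r)_\fP$.

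Suppose that $v(F(x))\ge\epsilon$ at all points of $A_r$. By Lemma \ref{lem:transfer}(ii), $F^N$ also vanishes in these local rings, for some $N=O(r)$. The ring $\overline R_{\infty,\fP}/F$ has dimension at most $b-1$, so its Hilbert-Samuel function gives
\[
\varrho_r\ll\sum_\fP{\rm length}\ \overline R_{\infty,\fP}/(F^N,I^j)\ll Nj^{\,b-1}\ll r^b\,p^{2r(b-1)}.
\]
For large $r$ this contradicts Step 1.
\end{proof}

Theorem \ref{C} follows, since an unramified twist of $x$ has determinant $\psi$ and gives the same value of $F$. Put $\overline M=(M/\varpi)_{Z_1}$.

\begin{cor}\label{cor:faithful}
No nonzero element of $R^\psi/\varpi$ acts nilpotently on $\overline M$.
\end{cor}

\begin{proof}
Each $\sigma_\chi$ is trivial on $Z_1$. So if $F^N$ kills $\overline M$, it kills every $M(\sigma_\chi)/\varpi$. By Lemma \ref{lem:transfer}(i) we have $v(F(x))\ge v(\varpi)/N$ on every $A_r$. Theorem \ref{thm:density} gives $F\in\varpi R^\psi$.
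\end{proof}

\subsection{Annihilators of the reductions of the types}
The next proposition is a quantitative faithfulness statement in characteristic $p$, in the spirit of the theorem of Ardakov and Wadsley on Verma modules \cite{AW}. We deduce it from the case of an affine group.

\begin{lemma}\label{lem:affine}
Let $V=\mathbb Z_p^l$. There is an integer $C\geq 1$ such that the following holds for $m\ge1$ and $s\ge Cm$. Let $\nu=\sum\nu(A,b)[x\mapsto Ax+b]$ be a $k$-linear combination of affine automorphisms of $V/p^s$ which kills $k[V/p^s]$. Then the pushforward of $\nu$ under $(A,b)\mapsto A\bmod p^m$ is zero.
\end{lemma}

\begin{proof}
Choose positive integers $d_1<\dots<d_l$ prime to $p$, and define a character
\[
\omega:V\to k[[z]]^\times,\qquad \omega(a)=\prod_i(1+z^{d_i})^{a_i}.
\]
The order of $\omega(a)-1$ is $w(a)=\min_i d_ip^{v(a_i)}$, since the finite terms in this minimum are distinct. In particular $\omega\bmod z^{p^s}$ factors through $V/p^s$. Put $D=d_lp^m$ and $V_0=\{a: w(a)\ge D\}$. This is a subgroup with $p^{m+c}V\subset V_0\subset p^mV$, where $c$ is fixed with $p^c\geq d_l$. The function $w$ is constant, and less than $D$, on each nonzero coset of $V_0$. Put
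\[
w_0=\sum_{0\ne\beta\in V/V_0}w(\beta)\ \le\ d_l\,p^{m+l(m+c)} .
\]
Choose $C$ so that $s\ge Cm$ implies $s\ge m+c$ and $p^s>lw_0$.

Fix representatives $\tilde\beta$ of the cosets. For $\alpha\in V/V_0$ put $Q_\alpha(Y)=\prod_{\beta\ne\alpha}(Y-\omega(\tilde\beta))$. If $a\in\alpha$, then $Q_\alpha(\omega(a))$ has order $w_0$, and its leading coefficient is independent of $a$. If $a\notin\alpha$, its order is at least $w_0-w(a-\alpha)+D>w_0$.

Let $e_1,\dots,e_l$ be the standard basis. Applying $\omega$ to the relation $\nu\cdot[x]=0$ gives
\[
\sum\nu(A,b)\,\omega(b)\prod_j\omega(Ae_j)^{x_j}\equiv0\pmod{z^{p^s}}\qquad\text{for all }x\in\mathbb Z_{\geq0}^l .
\]
Taking $k[[z]]$-linear combinations, we may replace the monomial by $\prod_jQ_{\alpha_j}(\omega(Ae_j))$, for any cosets $\alpha_1,\dots,\alpha_l$. The coefficient of $z^{lw_0}$ shows that the sum of the $\nu(A,b)$ with $Ae_j\in\alpha_j$ for all $j$ is zero. Since $V_0\subset p^mV$, the lemma follows.
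\end{proof}

\begin{prop}\label{prop:radon}
There is an integer $C$ such that for $m\ge1$ and $r=2Cm$, every element of $k[[G_1]]$ which kills $k[G_1/J_r]$ has image zero in $k[G_1/Z_1G(m)]$. The same holds for the right module $k[J_r\backslash G_1]$.
\end{prop}

\begin{proof}
Take $C$ from Lemma \ref{lem:affine} for $V=M_n(\cO_K)/\cO_{K'}$, and put $s=Cm$. The map $x\mapsto1+p^sx$ identifies $V/p^s$ with $J_s/J_{2s}$. The group $J_s$ acts on this set by affine maps: $G(s)$ acts by translations and $H_1$ by conjugation. An element $h\in H_1$ acts on $\cO_{K'}{\rm Fr}$ by $h/{\rm Fr}(h)$. So an element of $J_s$ whose linear part is trivial modulo $p^m$ lies in $Z_1G(m)$.

Write the given element as $\sum_gg\nu_g$, with $\nu_g\in k[[J_s]]$ and $g$ running over representatives of $G_1/J_s$. Each $\nu_g$ kills $k[J_s/J_{2s}]$. By Lemma \ref{lem:affine} it has image zero in $k[G_1/Z_1G(m)]$. The statement for right modules follows by inversion.
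\end{proof}

\begin{thm}\label{thm:local}
Let $F\in R^\psi$. Suppose that for every $r$ and every $\chi\in\Theta_r$, the values of $F$ at all points of $R^{\tau_\chi}$ are congruent to each other modulo $\varpi\Zpb$. Then the image of $F$ in $R^\psi/\varpi$ lies in $k$.
\end{thm}

\begin{proof}
Subtracting a constant, we may assume that $F$ lies in the maximal ideal. Let $\chi\in\Theta_r$ with $M(\sigma_\chi)\ne0$, and let $c_\chi$ be one of the values of $F$ on $R^{\tau_\chi}$. Choose $\cO'$ containing $c_\chi$; then $c_\chi\in\varpi'\cO'$. Apply Lemma \ref{lem:transfer}(ii) with $\Theta=\{\chi\}$ to $(F-c_\chi)^N$, where $N=O(r)$ is independent of $\chi$ and $\cO'$. It shows that $F^N$ kills $M(\sigma_\chi/\varpi_r)$. Summing over a twisting orbit, we see that $F^N$ kills $(M/\varpi)_{J_r}$.

Put $\overline S=S/\varpi$. The module $M/\varpi$ is finite free over $\overline S[[G_1]]$, and $F^N$ acts on it as right multiplication by a matrix over this ring. The entries of the matrix kill $\overline S[J_r\backslash G_1]$. Take $r=2Cm$ as in Proposition \ref{prop:radon}, and apply that proposition to the coefficient of each monomial of $\overline S$. We conclude that for every $m\geq1$ there is $N=O(m)$ such that $F^N$ kills $\overline M_{G(m)}$.

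The image $\overline G$ of $G(1)$ in $G_1/Z_1$ is uniform, and $\overline M$ is finite free over $\Lambda=\overline S[[\overline G]]$. The graded ring of $\Lambda$ for its maximal ideal is a polynomial ring. So the order function is a valuation ${\rm ord}$, which extends to the skew field of fractions of $\Lambda$. For a matrix, let ${\rm ord}$ be the minimum over the entries. Let $\mathbf F$ be the matrix of $F$ on $\overline M$. The image of $G(m)$ is $\overline G^{p^{m-1}}$, so we have shown
\[
{\rm ord}(\mathbf F^N)\ge p^{m-1}\qquad\text{for some }N=O(m).
\]

Suppose that $\mathbf F$ is not nilpotent. The Fitting decomposition over the skew field gives a matrix $\mathbf F'$ and a nonzero idempotent matrix $\mathbf e$ with $\mathbf F'^N\mathbf F^N=\mathbf e$ for all $N\ge1$. Then
\[
{\rm ord}(\mathbf F^N)\le{\rm ord}(\mathbf e)-N\,{\rm ord}(\mathbf F')=O(N),
\]
which is a contradiction for large $m$. So $F$ is nilpotent on $\overline M$, and Corollary \ref{cor:faithful} gives $F\in\varpi R^\psi$.
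\end{proof}

\section{Global functions on \texorpdfstring{$\cX_n$}{the Emerton-Gee stack}}

\subsection{Restriction to a supercuspidal locus}

\begin{para}
Let $\pb:\cZ\to k$ be a continuous $\cO$-algebra map, viewed also as a character of $G_K$, and let $\psi$ be its lift as in \ref{para:det}. Let $\cX^{\pb}$ and $\cX^\psi$ be the corresponding fibers of $\det$, so that $\cX^\pb$ is the special fiber of $\cX^\psi$. Fix $f\in\Gamma(\cX^\pb,\cO_{\cX^\pb})$. A representation $\rho:G_K\to\GL_n(\Zpb)$ with determinant $\psi$ has a value $f(\rho)\in\Zpb/\varpi$.
\end{para}

\begin{lemma}\label{lem:lattice}
The value $f(\rho)$ depends only on the isomorphism class of $\rho[1/p]$.
\end{lemma}

\begin{proof}
Work over a finite extension $\cO'$ with uniformizer $\varpi'$. Up to scaling, any two stable lattices are linked by a chain of stable lattices with $\varpi'T\subset T'\subset T$. In suitable bases, the representations on $T$ and $T'$ are the specializations at $(x,y)=(\varpi',1)$ and $(1,\varpi')$ of a representation in block form
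\[
\begin{pmatrix}\alpha&x\beta\\ y\gamma&\delta\end{pmatrix}
\qquad\text{over }\ \cO'[x,y]/(xy-\varpi'),
\]
where the blocks $\alpha,\beta,\gamma,\delta$ have entries in $\cO'$. Its reduction modulo $\varpi$ has open kernel and defines a morphism to $\cX^\pb$. The action $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$ of $\mathbb G_m$ changes this family by conjugation. So the pullback of $f$ has weight zero in $(\cO'/\varpi)[x,y]/(xy-\varpi')$, which means that it is constant.
\end{proof}

\begin{prop}\label{prop:flag}
Let $\chi\in\Theta_r$. The value $f(\rho)$ is the same for all potentially crystalline $\rho$ with determinant $\psi$, weights $\{0,\dots,n-1\}$ and inertial type $\tau_\chi$.
\end{prop}

\begin{proof}
We may assume that such $\rho$ exist, and we extend scalars to a large $\cO'$. A Weil-Deligne representation of type $\tau_\chi$ is induced from a character of $K'^\times$ extending $\chi$. It is thus absolutely irreducible and determined by its determinant. So all our $\rho$ have the same $(\varphi,\Gal(L_r/K))$-module $\Delta$. Let $\Fl$ be the flag variety of Hodge filtrations on $\Delta$ with the given weights. Since $\Delta$ is irreducible, all these filtrations are weakly admissible, hence admissible. The points of $\Fl(\overline E)$ therefore correspond bijectively to the representations $\rho[1/p]$.

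By \cite[4.8.12]{EG} our $\rho$ are the $\Zpb$-points of a closed substack of $\cX^\psi_{\cO'}$ which is a $p$-adic formal stack of finite type. Choose a smooth surjection onto it from $\Spf B$, with $B$ topologically of finite type over $\cO'$. Let $U$ be the reduced rigid generic fiber of $\Spf B$. It is an affinoid, and the Hodge filtration defines a surjection ${\rm per}:U(\overline E)\to\Fl(\overline E)$.

This map is a morphism of rigid spaces, cf.\ \cite[\S5.2]{EGH}. To see this, let $\cD_U$ be the family of $(\varphi,\Gamma)$-modules over the Robba ring given by overconvergence \cite{Por}, \cite[5.1.30]{EGH}. Let $\cD_0$ be the $(\varphi,\Gamma)$-module attached in \cite{Ber} to $\Delta$ with a filtration having a single jump, placed so that $\cD_0$ contains every fiber $\cD_u$. Each space $\Hom(\cD_u,\cD_0)$ is a line. As $U$ is reduced, the finiteness and base change theorems of \cite{KPX} give, locally on $U$, a map $\cD_U\to\cD_0\widehat\otimes\cO_U$ which is nonzero on each fiber. Localized at a zero of $t$, this is a family of lattices in constant relative position. The associated family of flags is the Hodge filtration.

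The classical points of $\Fl$ are dense in its adic space for the constructible topology \cite[\S4]{Hub}, and the image of $U$ is closed for that topology. So ${\rm per}$ is surjective on adic spaces. Being quasi-compact, it is a $v$-cover.

Let $\tilde f\in B$ lift the pullback of $f$. By Lemma \ref{lem:lattice}, the two pullbacks of $\tilde f$ to $U\times_\Fl U$ are congruent modulo $\varpi$ at all classical points. Their difference is therefore a section of $\varpi\cO^+$. Hence $\tilde f$ descends to a section of the $v$-sheaf $\cO^+/\varpi$ on $\Fl_\Cp$. This variety is proper, smooth and connected. By the primitive comparison theorem \cite[5.1]{Sch13}, together with \cite[8.8]{Sch17}, the map $\cO_\Cp/\varpi\to H^0_v(\Fl_\Cp,\cO^+/\varpi)$ is an almost isomorphism. So the difference of two values $f(\rho)$ is an element of $\cO_\Cp/\varpi$ killed by $\fm_\Cp$, and it is zero.
\end{proof}

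\subsection{Proof of the main theorem}

\begin{prop}\label{prop:fiber}
One has $\Gamma(\cX^\pb,\cO_{\cX^\pb})=k$.
\end{prop}

\begin{proof}
Let $f$ be a global function and $\rb$ a finite type point of $\cX^\pb$. After a finite extension of $k$, the ring $R^\psi/\varpi$ is a versal ring at $\rb$ \cite[3.6.3]{EG}. Let $F\in R^\psi$ lift the image of $f$. A point of $R^{\tau_\chi}$ has an unramified twist with determinant $\psi$ at which $F$ takes the same value. So Proposition \ref{prop:flag} verifies the hypothesis of Theorem \ref{thm:local}, and $f$ is a constant in the versal ring. The stack is noetherian, and $\rb$ was arbitrary. Hence $f^Q=f$ for some power $Q>1$ of $|k|$.

It remains to see that $\cX^\pb$ is geometrically connected. Let $\mathcal Y$ be the preimage under $\det$ of the torus $\mathbb G_{m,k}$ of unramified twists of $\pb$. It is geometrically connected by \cite[Theorem 4.1.1]{LSW}. Twisting by unramified characters makes $\mathbb G_m\times\cX^\pb\to\mathcal Y$ a $\mu_n$-torsor. So $\mu_n$ acts transitively on the geometric components of $\cX^\pb$. Every character $K^\times\to\overline k^\times$ extends to $K'^\times$, so some representation induced from a character of $G_{K'}$ has determinant $\pb$. This point is fixed by $\mu_n$, and therefore there is only one component.
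\end{proof}

\begin{thm}\label{thm:main}
Assume $p\nmid2n$. Let $A$ be a finitely generated $\cO/\varpi^a$-algebra with the discrete topology, and let $\cZ\to A$ be a continuous map of $\cO$-algebras. Put $\cX_A=\cX_n\times_{\Spf\cZ}\Spec A$. Then $A\to\Gamma(\cX_A,\cO_{\cX_A})$ is an isomorphism. Consequently
\[
\Gamma(\cX_n,\cO_{\cX_n}/\varpi^a)=\cZ/\varpi^a\qquad\text{and}\qquad\Gamma(\cX_n,\cO_{\cX_n})=\cZ .
\]
\end{thm}

\begin{proof}
The case $n=1$ is \cite[7.2.17]{EG}, so let $n\geq2$. The sum of the universal character and $n-1$ trivial characters is a section $s$ of $\det$. So the map is injective.

The morphism $\det$ is flat, by the description of the versal rings in \ref{para:det}. If $A$ is a finite field, the assertion is Proposition \ref{prop:fiber}, applied to an unramified extension of $E$. If $A$ is Artinian, flatness and induction show that the length of $\Gamma(\cX_A,\cO_{\cX_A})$ is at most that of $A$, so the map is bijective.

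In general, let $f$ be a global function with $s^*f=0$. By the Artinian case, $f$ vanishes on $\cX_{A/\fm^j}$ for all maximal ideals $\fm$ and all $j$. It thus vanishes in the versal ring at every finite type point, and $f=0$. The last assertions follow by taking the limit over the discrete quotients of $\cZ/\varpi^a$ and of $\cZ$.
\end{proof}

\section{Comparing with the Bernstein center}
\addtocounter{subsection}{1}
\setcounter{para}{0}

\begin{para}
Let $\cC_a$ be the center of the category of smooth representations of $G$ on $\cO/\varpi^a$-modules. The action of the center $K^\times$ of $G$ gives an injective map $\cZ/\varpi^a\to\cC_a$. For $a=1$ it is bijective, by the theorem of Ardakov and Schneider \cite{AS}.
\end{para}

\begin{cor}\label{cor:center}
Assume $p\nmid2n$. For every $a\ge1$ the maps
\[
\cC_a\longleftarrow\cZ/\varpi^a\xrightarrow{\ \det^*\ }\Gamma(\cX_n,\cO_{\cX_n}/\varpi^a)
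\]
are isomorphisms. In the limit, $\Gamma(\cX_n,\cO_{\cX_n})$ is the center of the category of smooth representations of $G$ on torsion $\cO$-modules.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main} only the surjectivity of the left map remains. An element of $\cC_a$ is the same as a family of endomorphisms of the generators $(\cO/\varpi^a)[G/U]$, for $U$ compact open, which commutes with all maps between them. The modules of such maps are free, with bases given by double cosets. Hence division by $\varpi$ identifies the kernel of $\cC_a\to\cC_1$ with $\cC_{a-1}$. The claim follows from the case $a=1$ by induction.
\end{proof}

\begin{para}
The expected relation between central characters and determinants involves a twist by a power of the cyclotomic character, as in \cite[\S6]{LSW}. That twist is an automorphism of $\cZ$, so Corollary \ref{cor:center} holds with this normalization as well.
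\end{para}

\end{document}
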